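\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz}
\usepackage[most]{tcolorbox}
\usepackage[colorlinks=true,linkcolor=blue!50!black,citecolor=blue!50!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Open Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtcolorbox{cdef}[1]{colback=pink!20,colframe=pink!80!black,coltitle=black,
fonttitle=\bfseries,title={Definition: #1}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\spr}{\mathsf{spr}}
\newcommand{\spar}{\mathsf{spar}}
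\newcommand{\rank}{\mathrm{rank}}
\newcommand{\BOX}{\mathrm{Box}}
\newcommand{\Above}{\mathrm{Above}}
\newcommand{\tp}{\mathsf{top}}
\newcommand{\bt}{\mathsf{bot}}
\newcommand{\lf}{\mathsf{left}}
\newcommand{\rt}{\mathsf{right}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bv}{\mathbf{e}}

\title{Polynomial Rigidity at Linear Rank for Explicit Rectangular Matrices,\\
with Applications to Spiky Rank and Range Searching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\eps>0$ we give an explicit Boolean matrix with $N$ columns and $\mathrm{poly}(N)$ rows whose rank cannot be reduced to $(1-\eps)N$ without changing $N^{1/2-\eps}$ entries per row on average. The best previous bound that we know of at linear rank is $2^{\Omega(\sqrt{\log N})}$ entries per row. The result follows from a time--space tradeoff for sparse factorizations, which also gives polynomial lower bounds for static linear data structures of any polynomial size, where the known bounds were logarithmic.

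We then show that static halfplane range counting in the group model requires polynomial query time when the space is near-linear. As a consequence, an explicit matrix of sign rank three has polynomially large spiky rank.

All of these bounds rest on one recent theorem, the existence of planar Euclidean spectral points of tensors from a preprint of OpenAI, which we use as a black box. The new ingredient is a way to apply it to polynomial evaluation through the commutation relation $\partial x-x\partial=1$.
\end{abstract}

\section{Introduction}

Many lower bound questions in complexity theory ask whether the rows of an explicit matrix can be assembled from a few vectors each, taken from a small common supply. In matrix rigidity the supply is the standard basis, and a subspace is given for free. In a linear data structure the supply is the memory. For the spiky rank of Hambardzumyan, Myasnikov, Riazanov, Shirley and Shraibman \cite{HMRSS26}, it is the collection of blocks of a spiky decomposition. The following notion covers all three.

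\begin{cdef}{Sparse Factorizations}
An \textbf{$(s,t)$-factorization} of a matrix $M\in\F^{m\times N}$ is an identity $M=AB$ in which $B$ has at most $s$ rows and $A$ has at most $mt$ nonzero entries. We call $s$ the \emph{space} and $t$ the \emph{time}. The entries of $A$ and $B$ are arbitrary elements of $\F$.
\end{cdef}

Our hard matrix records which points of a grid lie in which combinatorial boxes.

\begin{cdef}{The Box Matrix}
The \textbf{box matrix} $\BOX_{d,n}$ has a column for each point $a\in[d]^n$ and a row for each tuple $(Z_1,\dots,Z_n)$ of subsets of $[d]$. Its entry is $1$ if $a\in Z_1\times\dots\times Z_n$, and $0$ otherwise.

\medskip
It has $N=d^n$ columns and $m=2^{dn}$ rows. For constant $d$, the number of rows is polynomial in $N$, and each entry is computable in time $\mathrm{polylog}(N)$.
\end{cdef}

\subsection{Motivations and Earlier Work}

\paragraph{Spiky rank.} A matrix is \emph{spiky} if it consists of rank-one blocks on disjoint rows and columns, with zeros elsewhere. The spiky rank $\spr(M)$ is the least number of spiky matrices that sum to $M$. The measure was proposed in \cite{HMRSS26} as a route to rigid matrices and to lower bounds for ReLU circuits, and that paper proves explicit bounds of order $\log N$. To reach the target rank $\Omega(N)$ of Valiant's program, this route needs spiky rank $\Omega(N)$, and no explicit matrix is known to have it.

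\paragraph{Rigidity.} The rigidity $\cR_M(r)$ is the least number of entries of $M$ that must be changed to make its rank at most $r$. Valiant \cite{Val77} asked for explicit square matrices that need $N^{\Omega(1)}$ changes per row at rank $\Omega(N)$. At that rank the classical bounds \cite{Fri93,SSS97} give only a constant number.

Alon, Panigrahy and Yekhanin \cite{APY09} relaxed the question by allowing more rows than columns. They force $t$ changes in some row at rank $N/2$ with about $2^tN$ rows. With polynomially many rows this gives $t=\Theta(\log N)$.

\paragraph{Data structures.} A static linear data structure stores $s$ linear combinations of $N$ inputs and answers each query by combining $t$ of them. This gives an $(s,t)$-factorization of the query matrix. For explicit problems with polynomially many queries, the known lower bounds on $t$ are logarithmic even for linear space \cite{Lar12,DGW19}. Dvir, Golovnev and Weinstein \cite{DGW19} explained the difficulty by showing that $t=\omega(\log^2N)$ would already have new consequences for rigidity. See \cite{Vio19,RR20} for related connections.

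\paragraph{Euclidean prices.} A recent preprint of OpenAI \cite{OAI26a} constructs multiplicative and subadditive measures of tensors that reflect the geometry of the Euclidean plane. A companion preprint \cite{OAI26b} and a paper of Tomar \cite{Tom26} apply them to square matrices. They show, among other things, that the Walsh--Hadamard matrix needs $N^{(1+\sqrt2)/2}$ wires in depth two, so that its spiky rank is $\Omega(N^{0.207})$. They also show that explicit square matrices need $2^{\Omega(\sqrt{\log N})}$ changes per row at linear rank. This is the best bound at linear rank that we know of, and it is still $N^{o(1)}$.

\subsection{Results}

Every lower bound below uses the planar theorem of \cite{OAI26a}, stated here as Theorem~\ref{thm:flat}. That theorem comes from a recent preprint, and we do not reprove it. Beyond it we use only classical facts. Our main results are:
\begin{enumerate}
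\item Explicit $\mathrm{poly}(N)\times N$ Boolean matrices need $N^{1/2-\eps}$ changes per row at rank $(1-\eps)N$ (Section~\ref{sec:intro-rig}).
\item The box matrix has spiky rank $N^{1/4-\eps}$, even after a matrix of almost full rank is subtracted (Section~\ref{sec:intro-spr}).
\item Static halfspace range counting needs polynomial query time in the group model, already in the plane (Section~\ref{sec:intro-range}).
\end{enumerate}

The first two are special cases of one tradeoff. For $C\ge1$ let
\[
\tau(C)=\frac{C-\sqrt{C^2-1}}{2}.
\]
Thus $\tau(1)=1/2$, $\tau(5/4)=1/4$, and $\tau(C)\ge 1/(4C)$ for all $C$.

\begin{theorem}\label{thm:main}
For all $C\ge1$ and $\eps>0$ there are $\delta>0$ and $d_1$ such that the following holds for every $d\ge d_1$, all sufficiently large $n$, and every field. Let $N=d^n$, and let $L$ be a matrix of rank at most $N-N^{1-\delta}$. If $\BOX_{d,n}-L$ has an $(s,t)$-factorization with $s\le N^{C+\delta}$, then
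\[
t\ge N^{\tau(C)-\eps}.
\]
\end{theorem}

The case $L=0$ is a data structure lower bound for summing weights over boxes. Near-linear space forces query time $N^{1/2-\eps}$, and space $N^C$ forces query time $N^{1/(4C)-\eps}$. Both bounds hold for the average query.

\subsubsection{Application to Matrix Rigidity}\label{sec:intro-rig}

\begin{corollary}\label{cor:rig}
For every $\eps>0$ and all sufficiently large $N$ there is an explicit matrix $M\in\{0,1\}^{m\times N}$, with $m\le N^{O_\eps(1)}$, such that over every field
\[
\cR_M\big((1-\eps)N\big)\ \ge\ m\cdot N^{1/2-\eps}.
\]
\end{corollary}

In the language of \cite{APY09}, the rows form an explicit rigid set of polynomial size. Their average Hamming distance from any subspace of dimension $(1-\eps)N$ is at least $N^{1/2-\eps}$.

The rank and the number of changes per row are those that Valiant asked for, but the shape is not. The matrix has many more rows than columns, so no circuit lower bound follows from his argument. The square case remains open.

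\begin{problem}
Can the number of rows in Corollary~\ref{cor:rig} be reduced to $O(N)$, with $N^{\Omega(1)}$ changes per row?
\end{problem}

\subsubsection{Application to Spiky Rank}\label{sec:intro-spr}

\begin{corollary}\label{cor:spr}
For every $\eps>0$ there are $d$ and $\delta>0$ such that, for all sufficiently large $n$ and every matrix $L$ of rank at most $N-N^{1-\delta}$, where $N=d^n$,
\[
\spr(\BOX_{d,n}-L)\ \ge\ N^{1/4-\eps}.
\]
\end{corollary}

Here $N$ counts columns only. The two major open problems of \cite{HMRSS26} ask for square matrices of near-linear spiky rank, and we do not solve them. Remark~\ref{rem:limit} explains why our argument stops short of linear bounds.

\begin{problem}
Does $\BOX_{d,n}$ require time $N^{1-\eps}$ at near-linear space, for a large enough constant $d$?
\end{problem}

\subsubsection{Application to Range Searching and Circuits}\label{sec:intro-range}

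In halfspace range counting we are given $P$ weighted points in $\R^D$, and a query asks for the total weight in a halfspace. Linear space and query time $O(P^{1-1/D})$ suffice \cite{Mat93}. Polynomial lower bounds are known when subtraction is forbidden \cite{Cha89,BCP93}, and for dynamic structures with bounded coefficients \cite{Lar14}. For static structures in the \emph{group model}, where subtraction is allowed, we know of no earlier superlogarithmic bound. We allow arbitrary real or complex coefficients, and we call such structures \emph{linear}.

\begin{theorem}\label{thm:plane}
There is a constant $c>0$ and, for infinitely many $P$, an explicit set of $P$ points in the plane, for which every linear data structure for halfplane range counting with space at most $P^{1+c}$ has query time at least $P^{c}$.
\end{theorem}

The constant $c$ is small. In higher dimensions we recover the exponent of Theorem~\ref{thm:main}.

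\begin{theorem}\label{thm:high}
For all $C\ge 1$ and $\eps>0$ there is a dimension $D$ and, for infinitely many $P$, an explicit set of $P$ points in $\R^D$, for which every linear data structure for halfspace range counting with space at most $P^C$ has query time at least $P^{\tau(C)-\eps}$.
\end{theorem}

The Hamming distance matrix separates constant sign rank from spiky rank $\Omega(\sqrt{\log N})$ \cite{HMRSS26}. The planar bound makes this gap polynomial. Let $\Above_k$ be the square matrix with rows $(z,b)$ and columns $(y,w)$, all four being $k$-bit nonnegative integers, whose entry is $1$ if $w\le zy+b$ and $0$ otherwise.

\begin{corollary}\label{cor:above}
$\Above_k$ has sign rank at most $3$ and spiky rank $2^{\Omega(k)}$. Every $\Sigma\circ\mathrm{ReLU}$ circuit computing it has $2^{\Omega(k)}$ gates.
\end{corollary}

Exponential $\Sigma\circ\mathrm{ReLU}$ bounds for other functions appear in \cite{Tom26}. What Corollary~\ref{cor:above} adds is that a single point--line comparison is already hard.

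\subsubsection{Techniques}

We encode a matrix as a three-party tensor and place the parties in the plane. Two parties hold copies of the row index and sit at distance one from each other. The third holds the row itself and sits at height $h$ above their midpoint. Theorem~\ref{thm:flat} assigns a \emph{price} to this tensor. The price of any $m\times N$ matrix is at most $mN^h$. A factorization with near-linear space and time $t$ lowers it to roughly $mN^h\cdot t/\sqrt N$ when $h$ is large.

It remains to find a matrix whose price is close to the maximum. We use the matrix that evaluates set-multilinear polynomials. Its tensor can simulate multiplication of a polynomial by a monomial. Combining this with differentiation, through $\partial x-x\partial=1$, produces two identity matrices whose indices cross in the plane, and their price is known exactly.

The three-party encoding, the pricing of sparse vectors, and the general plan of certifying a high price through a second, reflected party come from \cite{OAI26b}, whose argument we know through the account in \cite[Section~1.4]{Tom26}. A similar reflection is used in \cite{LZ26}. Those arguments pair a tensor with a copy of itself. A small polynomial exponent for rectangular matrices may well be obtainable from them by taking tensor powers, although we have not seen it stated. The commutator argument, which gives an essentially maximal price, is to our knowledge new, as are the applications.

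\paragraph{Organization.} Section~\ref{sec:prelim} states the theorem of \cite{OAI26a} and the properties of prices. Section~\ref{sec:frame} develops the lower bound framework, and Section~\ref{sec:box} applies it to the box matrix. Section~\ref{sec:rig} derives the bounds on rigidity and spiky rank. Section~\ref{sec:range} treats range searching.

\section{Preliminaries}\label{sec:prelim}

We write $[k]=\{1,\dots,k\}$, and $\spar(A)$ for the number of nonzero entries of $A$. The bracket $[\mathcal E]$ is $1$ if the statement $\mathcal E$ holds and $0$ otherwise. Standard basis vectors are denoted $\bv_j$. A factorization over a field is also one over its algebraic closure, so we assume that $\F$ is algebraically closed.

\paragraph{Tensors and spectral points.} A \emph{tensor} on a finite set $J$ of parties is an element of $\bigotimes_{x\in J}V_x$, where each $V_x$ is a finite-dimensional space over $\F$. We say that $T'$ is a \emph{restriction} of $T$, and write $T'\le T$, if $T'$ is obtained from $T$ by applying a linear map at each party. Direct sums and tensor products are formed party by party. A tensor on a subset of $J$ is viewed as a tensor on $J$ by giving the other parties one-dimensional spaces.

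The \emph{wire} of dimension $k$ between parties $x$ and $y$ is $E^k_{x,y}=\sum_{j\in[k]}\bv_j\otimes\bv_j$.

\begin{definition}[\cite{Str88}]
A \emph{spectral point} on $J$ is a function $\phi$ from tensors on $J$ to nonnegative reals that is monotone under restriction and satisfies
\[
\phi(0)=0,\qquad \phi(1)=1,\qquad \phi(T\oplus T')=\phi(T)+\phi(T'),\qquad \phi(T\otimes T')=\phi(T)\phi(T').
\]
\end{definition}

For a finite set $J\subset\R^2$, let $W(J)$ be half the perimeter of its convex hull.

\begin{theorem}[Planar spectral points, {\cite{OAI26a}}]\label{thm:flat}
There are spectral points $\phi_J$, one on each finite noncollinear set $J\subset\R^2$, such that:
\begin{enumerate}[label=(\roman*),noitemsep]
\item $\phi_J(E^2_{x,y})^{W(J)}=2^{\|x-y\|_2}$ for all distinct $x,y\in J$;
\item $\phi_I(T)^{W(I)}=\phi_J(T)^{W(J)}$ for every noncollinear $I\subseteq J$ and every tensor $T$ on $I$.
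\end{enumerate}
\end{theorem}

For $\F=\C$ this is the form recorded in \cite[Theorem~A]{LZ26}. The preprint gives the construction over every field; see \cite[Sections~1.2 and~2.2]{Tom26}. The complex case alone suffices for all our results over $\R$ and $\C$.

\paragraph{The price.} Fix $h>0$ and $\eta>0$, and put
\[
h'=\frac1{4\eta},\qquad \lambda=\sqrt{h^2+\tfrac14},\qquad \lambda'=\sqrt{h'^2+\tfrac14}.
\]
Then $\lambda>1/2$ and $\lambda'-h'\le 1/(8h')=\eta/2$. We use the four parties of Figure~\ref{fig:kite}:
\[
\lf=(-\tfrac12,0),\qquad \rt=(\tfrac12,0),\qquad \tp=(0,h),\qquad \bt=(0,-h').
\]
Let $J$ be the set of all four, and let $\Delta=\{\tp,\lf,\rt\}$. Then $W(J)=\lambda+\lambda'$ and $W(\Delta)=\lambda+\frac12$. The \emph{price} of a tensor $T$ on $J$ is $\pi(T)=\phi_J(T)^{W(J)}$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.9]
\fill[pink!35] (0,1.8)--(-1,0)--(1,0)--cycle;
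\draw (0,1.8)--node[left]{$\lambda$}(-1,0)--node[left]{$\lambda'$}(0,-2.3)
 --node[right]{$\lambda'$}(1,0)--node[right]{$\lambda$}(0,1.8);
\draw[very thick,dashed] (-1,0)--(1,0);
\draw[very thick,dashed] (0,1.8)--(0,-2.3);
\fill (0,1.8) circle (2pt) node[above]{$\tp$};
\fill (0,-2.3) circle (2pt) node[below]{$\bt$};
\fill (-1,0) circle (2pt) node[left]{$\lf$};
\fill (1,0) circle (2pt) node[right]{$\rt$};
\end{tikzpicture}
\caption{A matrix is encoded on the shaded triangle. Lemma~\ref{lem:hard} uses it, together with wires on the two lower sides, to build the two dashed wires.}
\label{fig:kite}
\end{figure}

\begin{fact}[Properties of the price]\label{fact:price}\leavevmode
\begin{enumerate}[label=(P\arabic*),noitemsep]
\item\label{P1} $\pi$ is monotone under restriction and multiplicative under tensor products.
\item\label{P2} $\pi(T_1+\dots+T_k)\le k^{\lambda+\lambda'}\max_j\pi(T_j)$.
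\item\label{P3} $\pi(E^k_{x,y})=k^{\|x-y\|_2}$ for every $k\ge1$.
\item\label{P4} For tensors $T_1,\dots,T_k$ on $\Delta$, their direct sum on $\Delta$ has price at least $k^{\lambda+1/2}\min_j\pi(T_j)$. The tensor $\sum_{j\in[k]}\bv_j\otimes\bv_j\otimes\bv_j$ on $\Delta$ has price exactly $k^{\lambda+1/2}$.
\end{enumerate}
\end{fact}

\begin{proof}
\ref{P1} is inherited from $\phi_J$. \ref{P2} holds because a sum is a restriction of the direct sum. For \ref{P3}, choose $j$ with $2^j\le k^r<2^{j+1}$. Then $(E^2_{x,y})^{\otimes j}\le (E^k_{x,y})^{\otimes r}\le (E^2_{x,y})^{\otimes(j+1)}$. Apply (i), take $r$-th roots, and let $r\to\infty$. For \ref{P4}, part (ii) gives $\pi=\phi_\Delta^{\lambda+1/2}$ on tensors on $\Delta$, and $\phi_\Delta$ is additive.
\end{proof}

We will choose $h$ using the following calculation.

\begin{fact}\label{fact:tau}
For all $C\ge1$ and $\eps>0$ there is $h>0$ with $h-C(\lambda-\frac12)\ge\tau(C)-\eps$.
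\end{fact}

\begin{proof}
For $C>1$ take $h=1/(2\sqrt{C^2-1})$. Then $\lambda=Ch$, and the left side equals $\tau(C)$. For $C=1$ the left side tends to $1/2$ as $h\to\infty$.
\end{proof}

\section{Lower bound framework}\label{sec:frame}

We work with polynomials in $dn$ variables $x_{i,c}$, where $i\in[n]$ and $c\in[d]$. Throughout, $N=d^n$.

\begin{definition}
A set $X\subseteq\F^{n\times d}$ is \emph{$q$-interpolating} if every function $X\to\F$ is the restriction of a unique polynomial of degree at most $q-1$ in each variable. In that case $|X|=q^{dn}$.

The \emph{evaluation matrix} of a finite set $X\subseteq\F^{n\times d}$ has rows $z\in X$, columns $a\in[d]^n$, and entries
\[
M_X(z,a)=\prod_{i\in[n]}z_{i,a_i}.
\]
\end{definition}

For example, the grid $\Sigma^{n\times d}$ is $q$-interpolating whenever $|\Sigma|=q$. The evaluation matrix of $\{0,1\}^{n\times d}$ is $\BOX_{d,n}$.

\begin{theorem}\label{thm:frame}
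Let $h,\eta>0$, $d\ge d_0:=2^{2(\lambda+\lambda'+1)/\eta}$, and $q\ge2d$. If $X$ is $q$-interpolating, then every $(s,t)$-factorization of $M_X$ satisfies
\[
t\cdot s^{\lambda-1/2}\ \ge\ 2^{-\lambda-3/2}\,N^{h-\eta}.
\]
\end{theorem}

To a matrix $M$ we associate the tensor
\[
T_M=\sum_{z,a}M(z,a)\ \bv_a\otimes\bv_z\otimes\bv_z
\]
on $\Delta$, where $\tp$ holds the column index $a$, and both $\lf$ and $\rt$ hold the row index $z$. Theorem~\ref{thm:frame} follows at once from the two bounds on $\pi(T_M)$ in Lemmas~\ref{lem:cheap} and~\ref{lem:hard}.

\subsection{Sparse factorizations have low price}

The next lemma is a version of the pricing of sparse vectors in \cite[Lemma~3.2]{OAI26b} and \cite[Lemma~4.4]{Tom26}.

\begin{lemma}\label{lem:cheap}
If a matrix $M$ with $m$ rows has an $(s,t)$-factorization, then
\[
\pi(T_M)\le 2^{\lambda+3/2}\,s^{\lambda-1/2}\,mt.
\]
\end{lemma}

\begin{proof}
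Let $M=AB$ and $w=\spar(A)$, and assume $w>0$, since otherwise $M=0$. Delete the zero columns of $A$ and the matching rows of $B$. The claimed bound increases with $s$, so we may assume that $A$ has exactly $s\le w$ columns.

Put $k=\lceil w/s\rceil\le 2w/s$. Split each column of $A$ into columns with at most $k$ nonzero entries, repeating the corresponding row of $B$. This gives a factorization $M=A'B'$ with $s'\le s+w/k\le 2s$ columns in $A'$.

Let $z(i,1),z(i,2),\dots$ list the nonzero positions in column $i$ of $A'$. Start from
\[
\Big(\sum_{i\in[s']}\bv_i\otimes\bv_i\otimes\bv_i\Big)\otimes E^k_{\lf,\rt}.
\]
Here $\tp$ holds $i$, while $\lf$ and $\rt$ each hold a pair $(i,j)$. Apply the maps
\begin{align*}
\tp:&\quad \bv_i\mapsto\textstyle\sum_a B'(i,a)\,\bv_a,\\
\lf:&\quad \bv_{i,j}\mapsto A'(z(i,j),i)\,\bv_{z(i,j)},\\
\rt:&\quad \bv_{i,j}\mapsto \bv_{z(i,j)},
\end{align*}
where $\bv_{i,j}$ is sent to zero if $z(i,j)$ is undefined. The result is $T_M$. By \ref{P1}, \ref{P3} and \ref{P4}, we get $\pi(T_M)\le(2s)^{\lambda+1/2}\cdot 2w/s$. Finally, $w\le mt$.
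\end{proof}

\subsection{Evaluation matrices have high price}

\begin{lemma}\label{lem:hard}
If $d\ge d_0$, $q\ge 2d$, and $X$ is $q$-interpolating, then $\pi(T_{M_X})\ge |X|\cdot N^{h-\eta}$.
\end{lemma}

\begin{proof}
For $a,b\in[d]^n$ and $I\subseteq[n]$, write $\bar I=[n]\setminus I$ and
\[
x_a=\prod_{i\in[n]}x_{i,a_i},\qquad \partial_b^I=\prod_{i\in I}\frac{\partial}{\partial x_{i,b_i}}.
\]
The operator $\partial^I_b$ depends on $b$ only through its restriction $b_I$ to $I$.

\paragraph{The commutator identity.} As operators on polynomials over any field,
\[
\frac{\partial}{\partial x_{i,b_i}}\circ x_{i,a_i}-x_{i,a_i}\circ\frac{\partial}{\partial x_{i,b_i}}=[a_i=b_i].
\]
Multiply these $n$ identities and expand. Operators with different $i$ commute, so for every polynomial $f$,
\begin{equation}\label{eq:weyl}
\sum_{I\subseteq[n]}(-1)^{n-|I|}\ \partial_b^{I}\Big(x_a\cdot\partial_b^{\bar I}f\Big)=[a=b]\,f.
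\end{equation}

\paragraph{Multiplication through evaluation.} Let $K$ be the set of monomials of degree at most $q-2$ in each variable. Their span is closed under derivatives. For $z\in X$, let $\ell_z$ be the polynomial of degree at most $q-1$ in each variable that equals $1$ at $z$ and vanishes on the rest of $X$.

If $g$ lies in the span of $K$, then $x_ag$ has degree at most $q-1$ in each variable. By uniqueness of interpolation,
\begin{equation}\label{eq:interp}
x_a\,g=\sum_{z\in X}M_X(z,a)\,g(z)\,\ell_z.
\end{equation}
For $\mu,\nu\in K$ define
\[
\alpha_I(z,b_{\bar I},\mu)=(\partial_b^{\bar I}\mu)(z),\qquad
\beta_I(z,b_I,\nu)=\text{the coefficient of $\nu$ in }\partial_b^I\ell_z.
\]
Take $f=\mu$ in \eqref{eq:weyl}, substitute \eqref{eq:interp} with $g=\partial_b^{\bar I}\mu$, and compare the coefficients of $\nu$. This gives
\begin{equation}\label{eq:cross}
[a=b]\,[\mu=\nu]=\sum_{I\subseteq[n]}(-1)^{n-|I|}\sum_{z\in X}M_X(z,a)\,\alpha_I(z,b_{\bar I},\mu)\,\beta_I(z,b_I,\nu).
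\end{equation}

\paragraph{Pricing both sides.} Read \eqref{eq:cross} as an identity of tensors in which $\tp,\bt,\lf,\rt$ hold $a,b,\mu,\nu$, respectively. The left side is $E^N_{\tp,\bt}\otimes E^{|K|}_{\lf,\rt}$. By \ref{P1} and \ref{P3}, its price is $N^{h+h'}|K|$.

The term indexed by $I$ on the right side is a restriction of
\[
T_{M_X}\otimes E^{d^{\,n-|I|}}_{\bt,\lf}\otimes E^{d^{\,|I|}}_{\bt,\rt}.
\]
Indeed, label the two wires by $b_{\bar I}$ and $b_I$, so that $\bt$ holds all of $b$. Then $\lf$ holds $(z,b_{\bar I})$, which it maps to $\sum_\mu\alpha_I(z,b_{\bar I},\mu)\bv_\mu$. Likewise $\rt$ holds $(z,b_I)$, which it maps to $\sum_\nu\beta_I(z,b_I,\nu)\bv_\nu$. The sign can be absorbed into either map.

Both wires have length $\lambda'$, so each term has price at most $\pi(T_{M_X})N^{\lambda'}$. There are $2^n$ terms, and \ref{P2} yields
\[
N^{h+h'}|K|\ \le\ 2^{n(\lambda+\lambda')}\,N^{\lambda'}\,\pi(T_{M_X}).
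\]
Since $(1-1/q)^d\ge1-d/q\ge1/2$, we have $|K|=(q-1)^{dn}\ge2^{-n}|X|$. Therefore
\[
\pi(T_{M_X})\ \ge\ |X|\cdot N^{h}\cdot N^{-(\lambda'-h')}\cdot 2^{-n(\lambda+\lambda'+1)}.
\]
Each of the last two factors is at least $N^{-\eta/2}$, the first by the choice of $h'$ and the second because $d\ge d_0$.
\end{proof}

\begin{remark}\label{rem:limit}
Lemma~\ref{lem:hard} is tight up to $\eta$. Add a fifth party at the origin. For any $m\times N$ matrix $M$, the tensor $T_M$ is a restriction of three wires from the origin, of dimensions $m$, $m$ and $N$. Theorem~\ref{thm:flat} then gives $\pi(T_M)\le mN^h$. So no other matrix can yield a better exponent than $\tau(C)$ through Lemma~\ref{lem:cheap}.
\end{remark}

\section{Explicit lower bounds for the box matrix}\label{sec:box}

For a finite set $\Sigma\subseteq\F$, let $M_\Sigma$ denote the evaluation matrix of $\Sigma^{n\times d}$. Its row at $z$ is $z_1\otimes\dots\otimes z_n$, where $z_i\in\Sigma^d$ is the $i$-th row of $z$. To deduce Theorem~\ref{thm:main} from the framework, we must enlarge the alphabet $\{0,1\}$ and remove the matrix $L$.

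\subsection{Changing the alphabet}

\begin{lemma}\label{lem:alphabet}
Let $\Sigma,\Sigma'\subseteq\F$ be finite. Suppose that there are $\theta_1,\dots,\theta_k\in\F$ and maps $\sigma_1,\dots,\sigma_k\colon\Sigma'\to\Sigma$, each taking all values in $\Sigma$ equally often, such that $y=\sum_j\theta_j\sigma_j(y)$ for all $y\in\Sigma'$.

If $M_\Sigma-L$ has an $(s,t)$-factorization, then $M_{\Sigma'}-L'$ has an $(s,k^nt)$-factorization for some $L'$ with $\rank(L')\le\rank(L)$.
\end{lemma}

\begin{proof}
Apply the maps $\sigma_j$ to vectors coordinatewise. The row of $M_{\Sigma'}$ at $z$ equals
\[
\sum_{(j_1,\dots,j_n)\in[k]^n}\theta_{j_1}\cdots\theta_{j_n}\ \sigma_{j_1}(z_1)\otimes\dots\otimes\sigma_{j_n}(z_n).
\]
This expresses it through $k^n$ rows of $M_\Sigma$, and so defines a matrix $Q$ with $M_{\Sigma'}=QM_\Sigma$. If $M_\Sigma=L+AB$, then $M_{\Sigma'}=QL+(QA)B$.

For uniformly random $z$, each of the $k^n$ rows used is a uniformly random row of $M_\Sigma$. Hence the average row of $QA$ has at most $k^nt$ nonzero entries.
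\end{proof}

\subsection{Removing the low-rank part}

A factorization of $M-L$ computes $M$ on the kernel of $L$. If $M$ has enough symmetries, a few translates of that kernel span the whole space. We prove this with a standard supermodularity argument.

\begin{lemma}\label{lem:symmetry}
Let $M\in\F^{m\times N}$, and let $G$ be a finite group of invertible matrices that spans $\F^{N\times N}$. Suppose that for each $g\in G$ there is a permutation matrix $P_g$ with $Mg=P_gM$.

If $\rank(L)=N-\kappa<N$ and $M-L$ has an $(s,t)$-factorization, then $M$ has an $(\ell s,\ell t)$-factorization, where $\ell=\lfloor(N/\kappa)\ln N\rfloor+1$.
\end{lemma}

\begin{proof}
Let $U=\ker L$, a subspace of dimension $\kappa$. For a subspace $Y\subseteq\F^N$ put
\[
f(Y)=\frac1{|G|}\sum_{g\in G}\dim(Y\cap gU)-\frac\kappa N\dim Y.
\]
We claim that $f(Y)\le0$ for all $Y$. Since $(Y+Y')\cap gU$ contains $(Y\cap gU)+(Y'\cap gU)$, we have
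\[
f(Y+Y')+f(Y\cap Y')\ge f(Y)+f(Y').
\]
The function $f$ takes finitely many values, and by this inequality the sum of two maximizers is a maximizer. So there is a unique maximizer of largest dimension. It is invariant under $G$ because $f$ is. As $G$ spans all matrices, it must be $0$ or $\F^N$. In both cases $f$ vanishes, which proves the claim.

Thus for every $Y$ some $g$ satisfies $\dim(Y\cap gU)\le(\kappa/N)\dim Y$. Replacing $Y$ by $Y+gU$ multiplies its codimension by at most $1-\kappa/N$. Since $N(1-\kappa/N)^\ell<1$, we find $g_1,\dots,g_\ell$ with $\sum_jg_jU=\F^N$.

Choose matrices $Q_j$ with columns in $U$ such that $\sum_jg_jQ_j$ is the identity. Write $M=L+AB$. As $LQ_j=0$,
\[
M=\sum_{j\in[\ell]}Mg_jQ_j=\sum_{j\in[\ell]}P_{g_j}MQ_j=\sum_{j\in[\ell]}(P_{g_j}A)(BQ_j).
\]
This is an $(\ell s,\ell t)$-factorization.
\end{proof}

\subsection{The tradeoff}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
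By Fact~\ref{fact:tau}, choose $h$ with $h-C(\lambda-\frac12)\ge\tau(C)-\eps/5$. Put $\eta=\eps/5$ and $\delta=\eps/(20\lambda)$. Let $k=\lceil\log_2(2d)\rceil$. Choose $d_1\ge\max(d_0,2)$ so that $2k\le d^{\eps/5}$ for all $d\ge d_1$. Suppose that $\BOX_{d,n}-L$ has an $(s,t)$-factorization as in the statement.

\paragraph{Step 1: a symmetric alphabet.} In characteristic two, let $\Sigma=\{0,1\}$, so $M_\Sigma=\BOX_{d,n}$. Otherwise let $\Sigma=\{1,-1\}$, and apply Lemma~\ref{lem:alphabet} with $y=[y=1]-[y=-1]$. In both cases $M_\Sigma-L'$ has an $(s,2^nt)$-factorization for some $L'$ of rank at most $N-N^{1-\delta}$.

\paragraph{Step 2: removing $L'$.} Let $G_0$ be $\mathrm{GL}_d(\F_2)$ in characteristic two, and the group of signed permutation matrices otherwise. Right multiplication by an element of $G_0$ permutes $\Sigma^d$.

The span of $G_0$ is an algebra, and it is all of $\F^{d\times d}$. In the first case it contains every off-diagonal matrix unit, as the difference of a transvection and the identity. In the second case it contains all diagonal matrices and all permutation matrices.

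Hence $G=\{g_1\otimes\dots\otimes g_n:g_i\in G_0\}$ satisfies the hypothesis of Lemma~\ref{lem:symmetry} for $M_\Sigma$. So $M_\Sigma$ has an $(\ell s,\ell2^nt)$-factorization with $\ell\le N^\delta\ln N+1$. For large $n$ we have $\ell\le N^{2\delta}$.

\paragraph{Step 3: a large alphabet.} As $\F$ is infinite, there are $\theta_1,\dots,\theta_k$ such that the $2^k$ sums $\sum_j\theta_j\sigma_j$, with $\sigma\in\Sigma^k$, are distinct. Let $\Sigma'$ be the set of these sums. By Lemma~\ref{lem:alphabet}, $M_{\Sigma'}$ has a factorization with
\[
\text{space at most }N^{C+3\delta}\qquad\text{and}\qquad\text{time at most }N^{2\delta}(2k)^nt\le N^{2\delta+\eps/5}\,t.
\]

The grid $(\Sigma')^{n\times d}$ is $q$-interpolating with $q=2^k\ge2d$. Theorem~\ref{thm:frame} therefore gives
\[
t\ \ge\ 2^{-\lambda-3/2}\cdot N^{\,h-C(\lambda-1/2)\,-\,\eta\,-\,\eps/5\,-\,\delta(3\lambda+1/2)}.
\]
We have $\delta(3\lambda+\frac12)\le4\lambda\delta=\eps/5$, and $2^{\lambda+3/2}\le N^{\eps/5}$ for large $n$. Thus $t\ge N^{\tau(C)-\eps}$.
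\end{proof}

\section{Connection to matrix rigidity and spiky rank}\label{sec:rig}

\begin{proof}[Proof of Corollary~\ref{cor:rig}]
Take $d$ and $\delta$ from Theorem~\ref{thm:main} with $C=1$, and assume $\eps<1/2$. Choose $n$ so that $N'=d^n$ satisfies $N'/d<N\le N'$. Let $M$ consist of the first $N$ columns of $\BOX_{d,n}$. It has $m=2^{dn}=N^{O_\eps(1)}$ rows.

Suppose that $M=L+S$ with $\rank(L)\le(1-\eps)N$. Extend $L$ to $L'$ by the remaining columns of $\BOX_{d,n}$, and extend $S$ to $S'$ by zero columns. Then $\BOX_{d,n}-L'=S'$, and for large $N$,
\[
\rank(L')\le N'-\eps N\le N'-(N')^{1-\delta}.
\]
Multiplying $S'$ by the identity matrix is an $(N',\spar(S)/m)$-factorization. Hence $\spar(S)/m\ge(N')^{1/2-\eps}\ge N^{1/2-\eps}$.
\end{proof}

For spiky rank we use the following observation. Its analogue for blocky matrices underlies the connection between equality rank and depth-two linear circuits in \cite{AL25}.

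\begin{fact}\label{fact:spiky}
A matrix with $N$ columns and spiky rank $r$ has an $(rN,r)$-factorization.
\end{fact}

\begin{proof}
A spiky matrix has at most $N$ blocks, each an outer product, and each of its rows meets at most one block. So it has an $(N,1)$-factorization. Now add $r$ of these.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spr}]
Take $d$ and $\delta$ from Theorem~\ref{thm:main} with $C=5/4$, and let $r=\spr(\BOX_{d,n}-L)$. If $r>N^{1/4}$, we are done. Otherwise Fact~\ref{fact:spiky} gives an $(N^{5/4},r)$-factorization, so $r\ge N^{\tau(5/4)-\eps}=N^{1/4-\eps}$.
\end{proof}

\section{Connection to range searching}\label{sec:range}

In this section $\F=\C$. For a set of points and a finite family of halfspaces, the \emph{incidence matrix} $H$ has a row for each halfspace and a column for each point. A linear data structure with space $s$ and query time $t$ gives an $(s,t)$-factorization of $H$. It then also gives one of $HQ$, for every matrix $Q$.

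We choose $Q$ by telescoping. If $g$ is a function on the nonnegative integers and we set $g(-1)=0$, then
\begin{equation}\label{eq:tele}
g(u)=\sum_{0\le w<w_0}[w\le u]\,\big(g(w)-g(w-1)\big)\qquad\text{for all integers }0\le u<w_0.
\end{equation}

\subsection{Halfspaces in high dimension}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Choose $h$ with $h-C(\lambda-\frac12)\ge\tau(C)-\eps/4$. Put $\eta=\eps/4$, $d=\lceil d_0\rceil$ and $q=2d$. Let $D$ be a large constant, fixed below. We construct points in $\R^{D+1}$.

Let $n$ be a multiple of $D$. Put $p=q^{dn/D}$, and let $\omega$ be a primitive $p$-th root of unity. Label the $dn$ variables bijectively by the pairs $(j,k)$ with $j\in[D]$ and $0\le k<dn/D$. For $z\in\{0,\dots,p-1\}^D$, consider the assignment that gives variable $(j,k)$ the value $\omega^{z_jq^k}$. Let $X$ be the set of these assignments.

A monomial with exponents $e_{j,k}<q$ evaluates to $\omega^{\langle z,u\rangle}$, where $u_j=\sum_ke_{j,k}q^k$. The vector $u$ ranges bijectively over $\{0,\dots,p-1\}^D$. The Fourier matrix of $\Z_p^D$ is invertible, so $X$ is $q$-interpolating. Let $v(a)$ be the vector $u$ of the monomial $x_a$. These vectors are distinct, and
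\[
M_X(z,a)=\omega^{\langle z,v(a)\rangle},\qquad 0\le\langle z,v(a)\rangle<Dp^2.
\]

Take the $P=NDp^2$ points $(v(a),w)$, where $a\in[d]^n$ and $w$ is an integer with $0\le w<Dp^2$. Take the halfspaces $\{(y,w):w\le\langle z,y\rangle\}$. By \eqref{eq:tele} with $g(u)=\omega^u$, we have $M_X=HQ$ for some $Q$.

Write $q^{dn}=N^\gamma$, where $\gamma$ depends only on $d$. Then $P=DN^{1+2\gamma/D}$, so we can fix $D$ such that $N^h\ge P^{h-\eps/4}$ for all large $n$. For a data structure with $s\le P^C$, Theorem~\ref{thm:frame} gives
\[
t\ \ge\ 2^{-\lambda-3/2}\,P^{\,h-\eps/4-\eta-C(\lambda-1/2)}\ \ge\ P^{\tau(C)-\eps}
\]
for all large $n$.
\end{proof}

\subsection{Halfplanes}

In the plane, the previous construction would use more points than queries. We compensate by using the intercepts of the lines to embed many hard instances at once. As in \cite{CW90}, a progression-free set makes these instances independent.

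\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Take $h=2/3$ and $\eta=1/12$, so that $\lambda=5/6$. Put $d=\lceil d_0\rceil$, $q=2d$ and $Z=q^{dn}$. Let $R$ be a prime with $Z^2\le R\le2Z^2$, and let $\omega$ be a primitive $R$-th root of unity. Number the variables by $k(i,c)\in\{0,\dots,dn-1\}$, and put $v(a)=\sum_iq^{k(i,a_i)}$. These are $N$ distinct integers below $Z$.

\paragraph{The instance.} Take the $P=2RN$ points $(v(a),w)$ with integers $0\le w<2R$. Take the $ZR$ halfplanes
\[
\{(y,w):w\le zy+b\}\qquad\text{with integers }0\le z<Z,\ \ 0\le b<R.
\]
Note that $0\le zv(a)+b<2R$. Suppose that the incidence matrix $H$ has an $(s,t)$-factorization. By \eqref{eq:tele}, so does the matrix
\[
F\big((z,b),(a,\xi)\big)=\omega^{\xi(zv(a)+b)},\qquad 0\le\xi<R.
\]
Lemma~\ref{lem:cheap} gives
\begin{equation}\label{eq:up}
\pi(T_F)\le2^{7/3}\,s^{1/3}\,ZR\,t.
\end{equation}

\paragraph{Extracting independent instances.} By Behrend's theorem \cite{Beh46} there is a set $S\subseteq[(R-1)/2]$ of size $R^{1-o(1)}$ in which $\sigma+\sigma'=2\sigma''$ implies $\sigma=\sigma'=\sigma''$. Both sides of this equation are less than $R$, so the same holds modulo $R$.

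Restrict $T_F$ as follows. The party $\tp$ maps $\bv_{a,2\sigma}$ to $\bv_{a,\sigma}$ for $\sigma\in S$, and maps its other basis vectors to zero. Each of $\lf$ and $\rt$ maps $\bv_{z,b}$ to $\sum_{\sigma\in S}\omega^{-\sigma b}\,\bv_{z,\sigma}$. Since
\[
\sum_{0\le b<R}\omega^{(2\sigma''-\sigma-\sigma')b}=R\cdot[\sigma=\sigma'=\sigma'']\qquad\text{for }\sigma,\sigma',\sigma''\in S,
\]
the result is $R$ times the direct sum $\bigoplus_{\sigma\in S}T_{M_\sigma}$ on $\Delta$, where $M_\sigma(z,a)=\omega^{2\sigma zv(a)}$.

Fix $\sigma\in S$. The $Z$ numbers $y_z=\omega^{2\sigma z}$ are distinct, since $R$ is prime and $0<2\sigma<R$. Let $X_\sigma$ consist of the assignments that give variable number $k$ the value $y_z^{q^k}$. The monomials of degree less than $q$ in each variable evaluate to the powers $y_z^0,\dots,y_z^{Z-1}$, which form an invertible Vandermonde matrix. So $X_\sigma$ is $q$-interpolating, and its evaluation matrix is $M_\sigma$. By Lemma~\ref{lem:hard} and \ref{P4},
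\begin{equation}\label{eq:low}
\pi(T_F)\ge|S|^{4/3}\,Z\,N^{7/12}.
\end{equation}

\paragraph{Comparing the bounds.} There is a constant $\gamma$ with $R\le P\le N^\gamma$ for all large $n$. In particular $|S|\ge R\cdot N^{-o(1)}$. Let $c=1/(8\gamma)$, so that $P^c\le N^{1/8}$. If $s\le P^{1+c}$, then $s\le2RN^{9/8}$. Now \eqref{eq:up} and \eqref{eq:low} give
\[
t\ \ge\ N^{7/12-o(1)}\,(R/s)^{1/3}\ \ge\ N^{7/12-3/8-o(1)}\ =\ N^{5/24-o(1)}\ \ge\ P^c
\]
for all large $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:above}]
The matrix with entries $zy+b+(\frac12-w)$ has rank at most three, and it is positive exactly where $\Above_k$ equals one. Its other entries are negative.

In the proof of Theorem~\ref{thm:plane}, all of $z,b,v(a),w$ are less than $4q^{2dn}$. Take the largest $n$ with $4q^{2dn}\le2^k$. Then $H$ is a submatrix of $\Above_k$, and $P=2^{\Omega(k)}$. If $r=\spr(H)$ were less than $P^c$, then Fact~\ref{fact:spiky} would give a $(P^{1+c},r)$-factorization of $H$, which that proof rules out. Spiky rank does not increase when passing to a submatrix, so $\spr(\Above_k)\ge P^c=2^{\Omega(k)}$.

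Finally, a $\Sigma\circ\mathrm{ReLU}$ circuit for a matrix $M$ with $2k$-bit row and column indices has at least $\spr(M)/(3(2k+1))$ gates \cite[Section~5]{HMRSS26}.
\end{proof}

\begin{thebibliography}{HMRSS26}

\bibitem[AL25]{AL25}
Josh Alman and Baitian Li.
\newblock Kronecker powers, orthogonal vectors, and asymptotic spectra.
\newblock In \emph{FOCS}, 2025.

\bibitem[APY09]{APY09}
Noga Alon, Rina Panigrahy, and Sergey Yekhanin.
\newblock Deterministic approximation algorithms for the nearest codeword problem.
\newblock In \emph{APPROX--RANDOM}, 2009.

\bibitem[BCP93]{BCP93}
Herv\'e Br\"onnimann, Bernard Chazelle, and J\'anos Pach.
\newblock How hard is half-space range searching?
\newblock \emph{Discrete \& Computational Geometry}, 10, 1993.

\bibitem[Beh46]{Beh46}
Felix A. Behrend.
\newblock On sets of integers which contain no three terms in arithmetical progression.
\newblock \emph{Proceedings of the National Academy of Sciences}, 32, 1946.

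\bibitem[Cha89]{Cha89}
Bernard Chazelle.
\newblock Lower bounds on the complexity of polytope range searching.
\newblock \emph{Journal of the American Mathematical Society}, 2, 1989.

\bibitem[CW90]{CW90}
Don Coppersmith and Shmuel Winograd.
\newblock Matrix multiplication via arithmetic progressions.
\newblock \emph{Journal of Symbolic Computation}, 9, 1990.

\bibitem[DGW19]{DGW19}
Zeev Dvir, Alexander Golovnev, and Omri Weinstein.
\newblock Static data structure lower bounds imply rigidity.
\newblock In \emph{STOC}, 2019.

\bibitem[Fri93]{Fri93}
Joel Friedman.
\newblock A note on matrix rigidity.
\newblock \emph{Combinatorica}, 13, 1993.

\bibitem[HMRSS26]{HMRSS26}
Lianna Hambardzumyan, Konstantin Myasnikov, Artur Riazanov, Morgan Shirley, and Adi Shraibman.
\newblock Spiky rank and its applications to rigidity and circuits.
\newblock arXiv:2602.23503, 2026.

\bibitem[Lar12]{Lar12}
Kasper Green Larsen.
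\newblock Higher cell probe lower bounds for evaluating polynomials.
\newblock In \emph{FOCS}, 2012.

\bibitem[Lar14]{Lar14}
Kasper Green Larsen.
\newblock On range searching in the group model and combinatorial discrepancy.
\newblock \emph{SIAM Journal on Computing}, 43, 2014.

\bibitem[LZ26]{LZ26}
Yinchen Liu and Huanyi Zhou.
\newblock Exponential lower bounds on exact stabilizer rank of magic states.
\newblock arXiv:2612.02236, 2026.

\bibitem[Mat93]{Mat93}
Ji\v{r}\'i Matou\v{s}ek.
\newblock Range searching with efficient hierarchical cuttings.
\newblock \emph{Discrete \& Computational Geometry}, 10, 1993.

\bibitem[OAI26a]{OAI26a}
OpenAI.
\newblock Euclidean geometry in the asymptotic spectrum of tensors.
\newblock Preprint, November 24, 2026.

\bibitem[OAI26b]{OAI26b}
OpenAI.
\newblock Companion preprint on linear circuits for abelian character tables, 2026.
\newblock Reference 81 of \cite{Tom26}.

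\bibitem[RR20]{RR20}
Sivaramakrishnan Natarajan Ramamoorthy and Cyrus Rashtchian.
\newblock Equivalence of systematic linear data structures and matrix rigidity.
\newblock In \emph{ITCS}, 2020.

\bibitem[SSS97]{SSS97}
M. Amin Shokrollahi, Daniel A. Spielman, and Volker Stemann.
\newblock A remark on matrix rigidity.
\newblock \emph{Information Processing Letters}, 64, 1997.

\bibitem[Str88]{Str88}
Volker Strassen.
\newblock The asymptotic spectrum of tensors.
\newblock \emph{Journal f\"ur die reine und angewandte Mathematik}, 384, 1988.

\bibitem[Tom26]{Tom26}
Tejasvi Singh Tomar.
\newblock Lower bounds for inner product and Kronecker powers: composite moduli, threshold gates, and linear circuits of every depth.
\newblock arXiv:2612.00720, 2026.

\bibitem[Val77]{Val77}
Leslie G. Valiant.
\newblock Graph-theoretic arguments in low-level complexity.
\newblock In \emph{MFCS}, 1977.

\bibitem[Vio19]{Vio19}
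Emanuele Viola.
\newblock Lower bounds for data structures with space close to maximum imply circuit lower bounds.
\newblock \emph{Theory of Computing}, 15, 2019.

\end{thebibliography}
\end{document}
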